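\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title{On localization up to the Abou-Chacra--Anderson--Thouless threshold
on lattices and general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamical localization is proved for the Anderson model on $\Z^d$, $d$ large, in
the whole region predicted by Abou-Chacra, Anderson and Thouless: at disorder
$\lambda=2\kappa d\ln d$ it holds at the energies $E$ with
$4\rho(E/\lambda)<\kappa$, where $\rho$ is the single-site density. This replaces
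the constant $2\e$ in the Anderson--Schenker threshold by $4$, a value previously
reached on trees. We also compute the limit as $d\to\infty$ of the summed
eigenfunction correlator, which diverges at the boundary of this region. The
underlying estimate is a first-moment bound valid for arbitrary hopping matrices.
It lowers the threshold for the uniform law in every $d\ge3$, and gives
localization for hopping that decays like $|x|^{-d}(\ln|x|)^{-a}$ with $a>2$.
\end{abstract}

\section{Introduction}

The Anderson model
\begin{equation}\label{eq:H}
H=T+\lambda V_\omega,\qquad (V_\omega\psi)(x)=\omega(x)\psi(x),
\end{equation}
with $T$ the adjacency operator of $\Z^d$ and independent $\omega(x)$ of density
$\rho$, is localized when $\lambda$ is large. This can be shown by multiscale
analysis \cite{FS} or by fractional moments \cite{AM,A94,ASFH}; see the book
\cite{AW}. For the uniform law, recent preprints announce absolutely continuous
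spectrum at weak disorder when $d\ge3$ \cite{OA1} and pure point spectrum at all
disorders when $d=2$ \cite{OA2}. Our subject is how far the localized phase
extends when $d\ge3$.

Anderson \cite{And} gave two estimates for the critical disorder. For the uniform
law on $[-1,1]$, and with $\mu_d$ the connective constant of $\Z^d$, they are the
larger roots of
\begin{equation}\label{eq:two}
\lambda=\e\,\mu_d\ln\lambda\qquad\text{and}\qquad\lambda=2\mu_d\ln\lambda,
\end{equation}
the second up to a correction that is negligible for large $\lambda$. The first,
which we call $\lambda_{\mathrm{And}}$, treats the energy denominators along a
self-avoiding walk as independent. The second, known as his best estimate, takes
into account that a very small denominator makes the next one large. Abou-Chacra,
Anderson and Thouless \cite{ACAT} recovered it from their theory on a tree. For
large branching number $K$ that theory places the mobility edge at
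\begin{equation}\label{eq:ACAT}
4\rho(E/\lambda)\,K\ln\lambda=\lambda ,
\end{equation}
and the tree is expected to describe $\Z^d$ as $d\to\infty$; see for instance
\cite{TBT}.

On trees, \eqref{eq:ACAT} was established asymptotically by Bapst \cite{Bapst},
using the criterion of Aizenman and Warzel \cite{AW13}, and the mobility edges were
constructed by Aggarwal and Lopatto \cite{AL}. These proofs rely on the
independence of different branches. On $\Z^d$, Schenker \cite{Sch} proved
localization for $\lambda>\lambda_{\mathrm{And}}$. For a general density his
condition is \eqref{eq:ACAT} with $K=\mu_d$ and with $2\e\|\rho\|_\infty$ in place
of $4\rho(E/\lambda)$. Matos \cite{Matos} showed that this threshold is stable
under weak Hartree--Fock interactions, and recorded it as the best one available in
arbitrary dimension. We know of no later improvement.

Here we prove the localization half of the prediction \eqref{eq:ACAT} on $\Z^d$,
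including its dependence on the energy. For the uniform law we obtain an explicit
threshold $\lambda_d$ with $\lambda_d=2\mu_d(\ln\lambda_d+o(1))$, in agreement with
Anderson's best estimate. The bounds are asymptotically exact in the sense of
Theorem \ref{thm:exact} below. We do not prove delocalization on the other side of
\eqref{eq:ACAT}.

The proof shares its use of dressed variables with \cite{Matos} and its predecessor \cite{MS}. In
those papers $\omega(x)$ is dressed by an effective potential that depends on the
other sites. One passes from bare to dressed variables, measures the effect of
resampling a single coordinate, and closes the estimates by a subharmonicity
inequality. The model \eqref{eq:H} already contains such an effective potential,
namely the self-energy. The bounds of \cite{Sch,Matos} take a supremum over its
values. We keep track of it.

The obstacle on a graph with loops is that indirect paths may cancel the hopping
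between two neighbours. A small denominator at one of them then has no effect on
the other, and Anderson's correction disappears. We make no attempt to show that
such cancellations are rare. Instead we use that the cancelled hopping also appears
in the numerator of a second, exact formula for the amplitude. Choosing between the
two formulas for each realization of the disorder removes the divergence of the
first moment, so no fractional powers are needed.

\section{Setting, main theorems and outline of the proofs}

We study \eqref{eq:H} on $\ell^2(\mathbb G)$, with $\mathbb G$ countable and
$\lambda>0$, under the following hypotheses.
\begin{enumerate}
\item\label{a1} $T$ is Hermitian, has zero diagonal, and
$\|T\|_1:=\sup_x\sum_y|T(x,y)|<\infty$.
\item\label{a2} For every $x$, the conditional law of $\omega(x)$ given the other
variables has a density bounded by a fixed function $\rho\in L^1(\R)$, and
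$\rho(v)\le M/(1+|v|)$ for some $M$.
\end{enumerate}
Some of the results concern the standard case.
\begin{enumerate}[resume]
\item\label{a3} $\mathbb G=\Z^d$ with $d\ge2$, $T$ is the adjacency operator, and
the $\omega(x)$ are independent with density $\rho$.
\end{enumerate}

For finite $\Lambda\subset\mathbb G$, let $H_\Lambda$ be the restriction of $H$ to
$\ell^2(\Lambda)$. Its eigenfunction correlator in an interval $I$ is
\[
Q_\Lambda(x,y;I)=\sup\bigl\{|\langle\delta_x,f(H_\Lambda)\delta_y\rangle|:\
|f|\le 1_I\bigr\}.
\]
We write $\sum_{\gamma:x\to y}$ for a sum over the sequences
$x=\gamma_0,\dots,\gamma_n=y$, $n\ge0$, of distinct points of $\Lambda$.

\begin{thm}\label{thm:main}
Assume \ref{a1}--\ref{a2}. For $r>0$ and $\eta\in(0,1]$ there is
$C=C(\rho,r,\eta)$ with the following property. Suppose that
$\beta:=\|T\|_1/\lambda\le1/C$, and let $I$ be a bounded interval such that
$\rho(v)\le r$ whenever $\operatorname{dist}(v,I/\lambda)\le2\eta$. Then for all
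finite $\Lambda$ and $x,y\in\Lambda$,
\begin{equation}\label{eq:main}
\E\,Q_\Lambda(x,y;I)\le(1+C\beta)\frac{r|I|}{\lambda}\,Z_\Lambda(x,y),\qquad
Z_\Lambda(x,y):=\sum_{\gamma:x\to y}\prod_{k=1}^{n}
\Gamma\Bigl(\frac{|T(\gamma_{k-1},\gamma_k)|}{\lambda}\Bigr),
\end{equation}
where $\Gamma(b)=(1+C\beta)\,b\,\bigl(4r\ln(1/b)+C\bigr)$ and $\Gamma(0)=0$.
\end{thm}

The constant depends neither on $\mathbb G$ nor on $T$, so we may let the dimension
grow.

\begin{cor}\label{cor:highd}
Assume \ref{a1}--\ref{a3}. Let $J$ be a compact interval, and let $\kappa$ exceed
the supremum of $4\rho$ over some neighbourhood of $J$. There are $d_0$, $C$ and
$q<1$ such that for $d\ge d_0$, $\lambda\ge2\kappa d\ln d$, and all
$\Lambda$, $x$ and $n$,
\[
\sum_{y:\,|y-x|_1\ge n}\E\,Q_\Lambda(x,y;\lambda J)\le Cq^n .
\]
If $\kappa>4\|\rho\|_\infty$, then $d_0$ does not depend on $J$, and $H$ almost
surely has pure point spectrum.
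\end{cor}

The next result shows that nothing has been lost in the constant $4$.

\begin{thm}\label{thm:exact}
Assume \ref{a1}--\ref{a3} with $\rho$ continuous, and let $\lambda=2\kappa d\ln d$.
If $J$ is a compact interval on which $4\rho<\kappa$, then for any finite sets
$\Lambda=\Lambda(d)\supset\{-1,0,1\}^d$,
\begin{equation}\label{eq:exact}
\lim_{d\to\infty}\sum_{y\in\Lambda}\E\,Q_\Lambda(0,y;\lambda J)
=\int_J\frac{\rho(v)}{1-4\rho(v)/\kappa}\,dv .
\end{equation}
\end{thm}

\begin{rem}
Let $\rho$ be Lipschitz. If $\kappa\le4\|\rho\|_\infty$ and $v_0$ is the largest
solution of $4\rho(v_0)=\kappa$, the integral in \eqref{eq:exact} over
$[v_0+\delta,v_0+1]$ diverges as $\delta\to0$. Hence the sum in \eqref{eq:exact}
stays bounded as $d\to\infty$ for every compact interval $J$ \emph{if and only if}
$\kappa>4\|\rho\|_\infty$.
\end{rem}

For the uniform law all constants can be made explicit.

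\begin{thm}\label{thm:uniform}
Assume \ref{a3} with $\rho=\frac12 1_{[-1,1]}$. Write $L=\ln(1+\lambda)$, and let
$\lambda_d$ be the unique solution in $(\e^2,\infty)$ of
\begin{equation}\label{eq:thr}
\lambda=\mu_d\Bigl(2L+\frac{\ln L}{L-1}+\frac1\lambda\Bigr)
+\frac{2d\,(\e^2+2L)}{\lambda}.
\end{equation}
For $\lambda>\lambda_d$ there are $C,c>0$, independent of $\Lambda$, such that
$\E\,Q_\Lambda(x,y;\R)\le C\e^{-c|x-y|_1}$. Moreover
$\lambda_d<\lambda_{\mathrm{And}}$ for every $d\ge3$, and
$\lambda_d=2\mu_d(\ln\lambda_d+o(1))$ as $d\to\infty$.
\end{thm}

\begin{rem}
The bounds $\mu_3<4.74$ and $\mu_4<6.81$ of \cite{PT} give $\lambda_3<40$ and
$\lambda_4<62$. Inserted in the equation for $\lambda_{\mathrm{And}}$, the same
bounds give about $50.5$ and $81.5$.
\end{rem}

For long-range hopping, the criterion of \cite{AM} requires
$\sup_x\sum_y|T(x,y)|^s<\infty$ for some $s<1$; see \cite{JS} for recent work on
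power laws. Theorem \ref{thm:main} needs only one logarithm beyond summability.

\begin{cor}\label{cor:long}
Assume \ref{a1}--\ref{a2} and $\sup_x\sum_y|T(x,y)|\ln_+(1/|T(x,y)|)<\infty$. Then
for large $\lambda$ the spectrum of $H$ is almost surely pure point. This applies on
$\Z^d$ if $|T(x,y)|\le C|x-y|^{-d}\ln^{-a}(1+|x-y|)$ with $a>2$.
\end{cor}

\subsection{Outline: subharmonicity over subdomains}

At a fixed real energy we write the Green's function as
$G(x,y)=\Phi(x)/(\omega(x)-S(x))$, where the amplitude $\Phi(x)$ and the shifted
self-energy $S(x)$ do not depend on $\omega(x)$. The mean eigenfunction correlator
is bounded by the energy integral of $\E\,|\Phi(x)|\rho(S(x))$. We therefore study
averages $\E\,|\Phi(x)|w(S(x))$ for suitable weights $w$.

\begin{enumerate}[label=(\roman*)]
\item Step 1: Compute how $\Phi(x)$ and $S(x)$ depend on one variable $\omega(j)$.
\item Step 2: Integrate over $\omega(j)$, using $S(x)$ as the integration variable
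near a resonance. Non-resonant and resonant values each contribute $2$ to the
constant $4$.
\item Step 3: Show by resampling $\omega(j)$ that shifts of $S(x)$ comparable to
the width of the disorder carry little weight. This replaces $\|\rho\|_\infty$ by
the value of $\rho$ near the given energy.
\item Step 4: Solve the resulting inequality by the lemma below.
\end{enumerate}

Here and below, $\Lambda_x$ stands for $\Lambda\setminus\{x\}$.

\begin{lem}\label{lem:iter}
Fix $y$. Let $f_\Lambda(x)\in[0,\infty]$ be given for finite $\Lambda\ni x$, with
$f_\Lambda=0$ if $y\notin\Lambda$ and $f_\Lambda(y)\le F$. Suppose that for $x\ne y$
\[
f_\Lambda(x)\le\sum_{j\in\Lambda_x}\bigl[k(x,j)f_{\Lambda_x}(j)
+\epsilon(x,j)f_{\Lambda_j}(x)\bigr],
\]
where the coefficients are nonnegative and $\sum_j\epsilon(x,j)\le\epsilon<1$. Then
\[
f_\Lambda(x)\le F\sum_{\gamma:x\to y}\prod_{i=1}^n
\frac{k(\gamma_{i-1},\gamma_i)}{1-\epsilon}.
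\]
\end{lem}

\begin{proof}
Call the right side $z_\Lambda(x)$. Then $z_\Lambda(y)=F$ and
$z_{\Lambda_j}(x)\le z_\Lambda(x)$. For $x\ne y$, separating the first step gives
$\sum_jk(x,j)z_{\Lambda_x}(j)=(1-\epsilon)z_\Lambda(x)$. The claim follows by
induction on $|\Lambda|$.
\end{proof}

Step 1 is carried out in Section \ref{sec:id} and Steps 2--3 in Section
\ref{sec:lem}. Section \ref{sec:main} proves Theorem \ref{thm:main} and the
corollaries, and Section \ref{sec:rest} proves the other two theorems. Standard facts
about $Q_\Lambda$ are collected in the appendix.

\section{One-site identities for the self-energy}\label{sec:id}

From now on we divide $H$, and all energies, by $\lambda$. Thus $H=t+V_\omega$ with
$t=T/\lambda$ and $\sum_j|t(x,j)|\le\beta$. Fix $E\in\R$ and $y\in\mathbb G$.

By assumption \ref{a2}, any finitely many $\omega(x)$ have a joint density. Since
$\det(H_\Lambda-E)$ is a nonzero polynomial in $\omega$, all the matrices
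$G_\Lambda=(H_\Lambda-E)^{-1}$ exist almost surely. We set their entries to zero
outside $\Lambda\times\Lambda$. For $x\in\Lambda$ define
\[
S_\Lambda(x)=E+\sum_{j,k}t(x,j)G_{\Lambda_x}(j,k)t(k,x),\qquad
\Phi_\Lambda(x)=\delta_{xy}-\sum_jt(x,j)G_{\Lambda_x}(j,y).
\]
Neither depends on $\omega(x)$. Also $S_\Lambda(x)$ is real, $\Phi_\Lambda(y)=1$,
and $\Phi_\Lambda=0$ if $y\notin\Lambda$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
G_\Lambda(x,y)=\frac{\Phi_\Lambda(x)}{\omega(x)-S_\Lambda(x)} .
\end{equation}
The denominator is the dressed potential at $x$. For a function $w\ge0$ put
\[
\av{w}{\Lambda,x}=\E\bigl[|\Phi_\Lambda(x)|\,w(S_\Lambda(x))\bigr].
\]
As recalled in Appendix \ref{app:av},
\begin{equation}\label{eq:Q}
\E\,Q_\Lambda(x,y;I)\le\int_I\av{\rho}{\Lambda,x}\,dE,
\end{equation}
with equality under assumption \ref{a3}.

Now fix $x\in\Lambda$. For $j\in\Lambda_x$ write
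\[
b_j=|t(x,j)|,\qquad \alpha_j=\Phi_{\Lambda_x}(j),\qquad m_j=S_{\Lambda_x}(j),
\qquad u_j=\omega(j)-m_j,
\]
and define the dressed hopping
\[
\tau_j=t(x,j)-\sum_{k,l}t(x,k)G_{\Lambda\setminus\{x,j\}}(k,l)t(l,j).
\]
The quantities $\alpha_j$, $m_j$, $\tau_j$, $\Phi_{\Lambda_j}(x)$ and
$S_{\Lambda_j}(x)$ do not depend on $\omega(j)$.

\begin{lem}\label{lem:id}
Almost surely,
\begin{equation}\label{eq:sum}
\Phi_\Lambda(x)=\delta_{xy}-\sum_{j\in\Lambda_x}t(x,j)\frac{\alpha_j}{u_j},\qquad
S_\Lambda(x)=E+\sum_{j\in\Lambda_x}t(x,j)\frac{\bar\tau_j}{u_j},
\end{equation}
and for each single $j\in\Lambda_x$,
\begin{equation}\label{eq:one}
\Phi_\Lambda(x)=\Phi_{\Lambda_j}(x)-\tau_j\frac{\alpha_j}{u_j},\qquad
S_\Lambda(x)=S_{\Lambda_j}(x)+\frac{|\tau_j|^2}{u_j}.
\end{equation}
\end{lem}

\begin{proof}
Let $G'=G_{\Lambda\setminus\{x,j\}}$ and $h=\delta_j-G't(\cdot,j)$. The Schur
complement formula at $j$ reads
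\[
G_{\Lambda_x}(k,l)=G'(k,l)+h(k)\overline{h(l)}/u_j .
\]
Here $h(j)=1$, $\overline{h(y)}=\alpha_j$ and $\sum_kt(x,k)h(k)=\tau_j$. Inserting
this in the definitions gives \eqref{eq:one}. Taking $k=j$ gives
$G_{\Lambda_x}(j,y)=\alpha_j/u_j$ and
$\sum_lG_{\Lambda_x}(j,l)t(l,x)=\bar\tau_j/u_j$, which yields \eqref{eq:sum}.
\end{proof}

\section{Two lemmas on one-site averages}\label{sec:lem}

On a tree $\tau_j=t(x,j)$ for every neighbour $j$ of $x$. In general we know
nothing about $\tau_j$, and the main feature of the next lemma is that $\tau_j$
does not appear in its conclusion.

\begin{lem}\label{lem:step}
Let $w:\R\to(0,1]$ be even, nonincreasing on $[0,\infty)$ and equal to $1$ on
$[-1,1]$. Suppose that $1/w$ is $p$-Lipschitz and that
$\ell:=\int_1^\infty w(\sigma)\,d\sigma/\sigma<\infty$. If $x\ne y$ and all
$b_j\le\e^{-2}$, then
\begin{equation}\label{eq:step}
\av{w}{\Lambda,x}\le\sum_{j\in\Lambda_x}\av{\mathcal J_{b_j}}{\Lambda_x,j}
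+\|\rho\|_\infty\bigl(2\e^2+p(3+\ell)\bigr)\sum_{j\in\Lambda_x}b_j^2\,
\av{w}{\Lambda_j,x},
\end{equation}
where $\mathcal J_0=0$ and
\[
\mathcal J_b(m)=b\int_{|u|>b}\frac{\rho(m+u)}{|u|}\,du
+2b\bigl(\ln(1+1/b)+\ell\bigr)\sup_{|u|\le b}\rho(m+u).
\]
\end{lem}

\begin{proof}
Call $j$ \emph{screened} if $|\tau_j|<b_j$ and $|u_j|\le\e^2b_j^2$. Set
$c_j=|\tau_j|$ if $j$ is screened and $c_j=b_j$ otherwise. Then
\begin{equation}\label{eq:pointwise}
|\Phi_\Lambda(x)|\le\sum_jc_j\frac{|\alpha_j|}{|u_j|}
+\sum_{j\ \mathrm{screened}}|\Phi_{\Lambda_j}(x)| .
\end{equation}
Indeed, if no site is screened this follows from \eqref{eq:sum}. If some $j$ is
screened, it follows from \eqref{eq:one} for that $j$ alone.

Multiply \eqref{eq:pointwise} by $w(S_\Lambda(x))$. In the terms with index $j$,
use \eqref{eq:one} for $S_\Lambda(x)$ and condition on all variables except
$\omega(j)$. We may assume $b_j>0$. Drop the index $j$ and put
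$\sigma=S_{\Lambda_j}(x)$. The conditional density of $u$ is at most $\rho(m+u)$.
On $|u|>b$ we use $c\le b$ and $w\le1$, which gives the first term of
$\mathcal J_b$. It remains to prove
\begin{align}
\int_{|u|\le b}\frac{c}{|u|}\,w\Bigl(\sigma+\frac{|\tau|^2}{u}\Bigr)du
&\le2b\bigl(\ln(1+1/b)+\ell\bigr),\label{eq:near}\\
\int_{|u|\le\e^2b^2}w\Bigl(\sigma+\frac{|\tau|^2}{u}\Bigr)du
&\le b^2\bigl(2\e^2+p(3+\ell)\bigr)w(\sigma)\qquad\text{if }|\tau|<b.\label{eq:rem}
\end{align}
Both are immediate if $\tau=0$, so let $\theta=|\tau|/b>0$. Substitute
$z=|\tau|^2/u$, so that $du/|u|=dz/|z|$. Write $w=\int1_{[-a,a]}\,\nu(da)$, where
$\nu$ is a probability measure on $[1,\infty)$ with $\int\ln a\,\nu(da)=\ell$.

Consider \eqref{eq:near} with $1_{[-a,a]}$ in place of $w$. The integral runs over a
subset of $\{|z|\ge\theta^2b\}$ of measure at most $2a$, and $c/|z|$ is a
nonincreasing function of $|z|$. It is therefore at most
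\[
2\int_{\theta^2b}^{\theta^2b+a}c\,\frac{dz}{z}.
\]
If $\theta\ge1$, then $c=b$ and this is at most $2b\ln(1+a/b)$. If $\theta<1$, then
$c$ drops from $b$ to $\theta b$ at $z_1=\theta^2\e^{-2}\in[\theta^2b,a]$, and the
expression equals
\[
2b\Bigl[\ln\frac1{\e^2b}+\theta\ln\frac{\e^2(a+\theta^2b)}{\theta^2}\Bigr]
\le2b\Bigl[\ln\frac1b-2+2\theta(1-\ln\theta)+\ln(a+b)\Bigr]
\le2b\ln\Bigl(1+\frac ab\Bigr).
\]
We used $a\ge1$ and $\theta(1-\ln\theta)\le1$. Since
$\ln(1+a/b)\le\ln(1+1/b)+\ln a$, integration against $\nu$ proves \eqref{eq:near}.

For \eqref{eq:rem} we may take $\sigma\ge0$ by symmetry. If $z>0$, then
$w(\sigma+z)\le w(\sigma)$. If $z<0$, the Lipschitz condition gives
$w(\sigma+z)\le w(\sigma)\bigl(1+p|z|w(\sigma+z)\bigr)$. Hence the left side of
\eqref{eq:rem} is at most
\[
w(\sigma)\Bigl[2\e^2b^2+p\,\theta^2b^2\int_{-\infty}^{-z_1}w(\sigma+z)
\frac{dz}{|z|}\Bigr].
\]
By the same decomposition of $w$, the last integral is at most
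$\ln(1+2/z_1)+\ell$. Finally,
$\theta^2\ln(1+2\e^2/\theta^2)\le\ln(1+2\e^2)<3$ for $\theta<1$.
\end{proof}

The second lemma controls large shifts of the self-energy.

\begin{lem}\label{lem:shift}
Let $R\ge1$, $\eta>0$ and $\beta\le\eta/2$. Put
\begin{equation}\label{eq:wchi}
w(\sigma)=\min\bigl\{1,(R/|\sigma|)^{1/2}\bigr\},\qquad
\chi(\sigma)=1\{|\sigma|\le R,\ |\sigma-E|>\eta\}.
\end{equation}
There is $C=C(\rho,R,\eta)$ such that, for all $x\in\Lambda$,
\[
\av{\chi}{\Lambda,x}\le C\beta\,\av{w}{\Lambda,x}
+C\sum_{j\in\Lambda_x}b_j\av{w}{\Lambda_x,j}.
\]
\end{lem}

\begin{proof}
Let $\varphi_j=|\tau_j/u_j|$. By \eqref{eq:sum},
$|S_\Lambda(x)-E|\le\beta+\sum_jb_j\varphi_j1\{\varphi_j>1\}$. Therefore
\begin{equation}\label{eq:chi}
\chi(S_\Lambda(x))\le\frac2\eta\sum_jb_j\varphi_j\,
1\{\varphi_j>1,\ |S_\Lambda(x)|\le R\}.
\end{equation}
Fix $j$ and all variables except $v=\omega(j)$. Drop the indices, and regard
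$\Phi=\Phi_\Lambda(x)$, $S=S_\Lambda(x)$ and $\varphi$ as functions of $v$. Let
$B=\{v:\varphi(v)>1,\ |S(v)|\le R\}$. We may assume $\tau\ne0$. By \eqref{eq:one},
the map $v\mapsto S(v)$ is injective with Jacobian $\varphi(v)^2$, so
\begin{equation}\label{eq:jac}
\int_B\varphi(v)^2\,dv\le2R .
\end{equation}

By assumption \ref{a2} there are $R_1,c_1>0$, depending only on $\rho$, such that
\[
B'=\{v':|v'|\le R_1,\ |v'-m|\ge c_1\}
\]
has conditional probability at least $1/2$. For $v'\in B'$ we have
$1+|m|\le C|v'-m|$, and hence $|v-m|/|v'-m|\le C(1+|v|)$. So \eqref{eq:one} gives
\begin{align*}
|\Phi(v)-\Phi(v')|&=\varphi(v)|\alpha|\frac{|v-v'|}{|v'-m|}
\le C\varphi(v)(1+|v|)\,|\alpha|\,w(m),\\
|S(v)-S(v')|&=\varphi(v)^2|v-v'|\frac{|v-m|}{|v'-m|}\le C\varphi(v)^2(1+|v|)^2 .
\end{align*}
If $v\in B$, the second line implies $1\le C\varphi(v)(1+|v|)\,w(S(v'))$. Combining
this with the first line,
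\[
|\Phi(v)|\le C\varphi(v)(1+|v|)\bigl[\,|\Phi(v')|w(S(v'))+|\alpha|w(m)\bigr].
\]
Multiply by $\varphi(v)\rho(v)$ and use $\rho(v)(1+|v|)\le M$ and \eqref{eq:jac}.
This yields
\[
\int_B|\Phi(v)|\varphi(v)\rho(v)\,dv\le
C\bigl[\,|\Phi(v')|w(S(v'))+|\alpha|w(m)\bigr].
\]
Average over $v'\in B'$ with the conditional law of $\omega(j)$, and then over the
other variables. We obtain
\[
\E\bigl[|\Phi_\Lambda(x)|\varphi_j1\{\varphi_j>1,\,|S_\Lambda(x)|\le R\}\bigr]
\le C\av{w}{\Lambda,x}+C\av{w}{\Lambda_x,j}.
\]
Together with \eqref{eq:chi}, this proves the lemma.
\end{proof}

\section{Summing over walks: proofs of Theorem \ref{thm:main} and the corollaries}
\label{sec:main}

Let $R=\max\{1,M/r\}$, take $w$ and $\chi$ from \eqref{eq:wchi}, and put
\[
W=w+R\chi,\qquad \rho_\eta(m)=\sup_{|u|\le\eta}\rho(m+u).
\]
Suppose that $\rho\le r$ on $[E-2\eta,E+2\eta]$. Then
\begin{equation}\label{eq:dom}
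\rho\le\rho_\eta\le rW,\qquad \rho_\eta\le Mw .
\end{equation}
Indeed, for $|m|>R$ we have $\rho_\eta(m)\le M/|m|\le\min\{r,M\}\,w(m)$. For
$|m|\le R$ we have $\rho_\eta(m)\le M\le rR$, and $\rho_\eta(m)\le r$ if
$|m-E|\le\eta$. By \eqref{eq:Q} and \eqref{eq:dom}, Theorem \ref{thm:main} follows
from a bound at fixed energy.

\begin{prop}\label{prop:fixed}
In this setting there is $C=C(\rho,r,\eta)$ such that, if $\beta\le1/C$, then
\[
\av{W}{\Lambda,x}\le(1+C\beta)Z_\Lambda(x,y).
\]
\end{prop}

\begin{proof}
We may assume $\beta\le\min\{\e^{-2},\eta/2\}$. For $0<b\le\eta$,
\begin{equation}\label{eq:far}
\int_{|u|>b}\frac{\rho(m+u)}{|u|}\,du\le2\rho_\eta(m)\ln(1/b)+Cw(m).
\end{equation}
The first term accounts for $b<|u|\le\eta$. The remaining integral is always at
most $\|\rho\|_1/\eta$. For $|m|>2$, splitting it at $|u|=|m|/2$ bounds it by
$C\ln(|m|)/|m|$. This proves \eqref{eq:far}.

The weight $w$ satisfies the hypotheses of Lemma \ref{lem:step} with $p=1$ and
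$\ell=2+\ln R$. By \eqref{eq:far} and \eqref{eq:dom},
\[
\mathcal J_b\le b\bigl(4\ln(1/b)\rho_\eta+Cw\bigr)\le b\bigl(4r\ln(1/b)+C\bigr)W .
\]
Set $f_\Lambda(x)=\av{W}{\Lambda,x}$. Lemma \ref{lem:shift} gives
\[
f_\Lambda(x)\le(1+C\beta)\av{w}{\Lambda,x}+C\sum_jb_jf_{\Lambda_x}(j).
\]
For $x=y$ the sum vanishes, so $f_\Lambda(y)\le1+C\beta$. For $x\ne y$ we insert
\eqref{eq:step} and find
\[
f_\Lambda(x)\le(1+C\beta)\sum_jb_j\bigl(4r\ln(1/b_j)+C\bigr)f_{\Lambda_x}(j)
+C\sum_jb_j^2f_{\Lambda_j}(x).
\]
Apply Lemma \ref{lem:iter} with $\epsilon=C\beta^2$ and enlarge $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:highd}]
Choose $\eta$ and $r<\kappa/4$ so that Theorem \ref{thm:main} applies to
$I=\lambda J$. Uniformly in $\lambda\ge2\kappa d\ln d$, we have
$\beta=2d/\lambda\to0$ and $2d\,\Gamma(1/\lambda)\le4r/\kappa+o(1)$. Thus
$2d\,\Gamma(1/\lambda)\le q<1$ for large $d$. There are at most $(2d)^n$ walks of
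length $n$ from $x$, so summing \eqref{eq:main} gives the bound. If
$\kappa>4\|\rho\|_\infty$, take $r=\|\rho\|_\infty$ and $\eta=1$ for every $J$, and
use Appendix \ref{app:inf}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:long}]
Take $r=M$ and $\eta=1$. The hypothesis gives
$\sup_x\sum_y\Gamma(|T(x,y)|/\lambda)=O(\lambda^{-1}\ln\lambda)$. Hence
$\sum_yZ_\Lambda(x,y)\le2$ for large $\lambda$, and Appendix \ref{app:inf} applies
to every bounded interval.
\end{proof}

\section{Proofs of Theorems \ref{thm:uniform} and \ref{thm:exact}}\label{sec:rest}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Recall that $\mu_d\ge d$. The right side of \eqref{eq:thr}, divided by $\lambda$,
exceeds $1$ at $\lambda=\e^2$ and decreases strictly to $0$. So $\lambda_d$ is well
defined, and for $\lambda>\lambda_d$ the left side of \eqref{eq:thr} is the larger
one.

Let $b=1/\lambda$, so that $L=\ln(1+1/b)$. Apply Lemma \ref{lem:step} to
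\[
w(\sigma)=\frac1{1+L\,(|\sigma|-1-b)_+}.
\]
Here $p=L$, and for $\lambda\ge\e^2$,
\[
\ell\le b+\int_0^\infty\frac{ds}{(1+s)(1+Ls)}=\frac1\lambda+\frac{\ln L}{L-1}<1 .
\]
We claim that $\mathcal J_b\le b(2L+\ell)w$. For every $m$, rearrangement gives
\[
\int_{|u|>b}\frac{\rho(m+u)}{|u|}\,du\le\int_b^{1+b}\frac{du}u=L,
\]
which proves the claim for $|m|\le1+b$. If $|m|=1+b+s$ with $s>0$, the second term
of $\mathcal J_b$ vanishes, and
\[
\frac{\mathcal J_b(m)}{w(m)}=\frac b2(1+Ls)\ln\Bigl(1+\frac2{b+s}\Bigr)
\le\frac b2\ln\Bigl(1+\frac2b\Bigr)+bL\le2bL .
\]
Next, $\|\rho\|_\infty(2\e^2+p(3+\ell))\le\e^2+2L$. Lemma \ref{lem:iter} therefore
yields
\[
\av{w}{\Lambda,x}\le\sum_{n\ge0}c_n(x,y)\,g^n,\qquad
g=\frac{2L+\ell}{\lambda-2d(\e^2+2L)/\lambda},
\]
where $c_n(x,y)$ counts the $n$-step self-avoiding walks from $x$ to $y$. Since
$\lambda>\lambda_d$, we have $0<g<1/\mu_d$. As in \cite{Sch}, the definition of
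$\mu_d$ then shows that the series decays exponentially in $|x-y|_1$. Finally,
$\rho\le w/2$ and the rescaled spectrum lies in $[-1-2db,1+2db]$, so \eqref{eq:Q}
gives the bound on $Q_\Lambda$.

The asymptotics of $\lambda_d$ follow from \eqref{eq:thr} and $d\le\mu_d$. For the
comparison with $\lambda_{\mathrm{And}}$, note that
\[
2L+\frac{\ln L}{L-1}+\frac{1+2\e^2+4L}{\lambda}<\e\ln\lambda
\qquad(\lambda\ge20).
\]
Indeed, at $\lambda=20$ the two sides are $8.03\ldots$ and $8.14\ldots$, and their
difference increases with $\lambda$. For $d\ge3$ we have $\lambda_{\mathrm{And}}>20$.
Using $d\le\mu_d$ once more, the right side of \eqref{eq:thr} is less than $\lambda$
at $\lambda=\lambda_{\mathrm{And}}$. Hence $\lambda_d<\lambda_{\mathrm{And}}$.
\end{proof}

In the last proof we change variables from the potential along a path to the wave
function on it. Substitutions of this kind go back to Kunz and Souillard \cite{KS}
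and Wegner \cite{Weg}.

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $b=1/\lambda$, so that $2db\to0$ and $2db\ln\lambda\to1/\kappa$.

For the upper bound, divide $J$ into short intervals $J_i$, and choose
$r_i<\kappa/4$ slightly above $\max_{J_i}\rho$. By Theorem \ref{thm:main}, the upper
limit of the sum in \eqref{eq:exact} is at most
$\sum_i|J_i|r_i/(1-4r_i/\kappa)$. Refining the partition gives the integral.

For the lower bound, fix $E\in J$ and $n\ge0$. Let $y\in\{-1,0,1\}^d$ have exactly
$n$ nonzero coordinates. We will show that, uniformly in $y$ and $\Lambda$,
\begin{equation}\label{eq:lower}
\av{\rho}{\Lambda,0}\ge n!\,(4b\ln\lambda)^n\bigl(\rho(E)^{n+1}-o(1)\bigr).
\end{equation}
There are $2^n\binom dn\sim(2d)^n/n!$ such points $y$, so together they contribute
at least $\rho(E)(4\rho(E)/\kappa)^n-o(1)$. Summing over $n$, the equality in
\eqref{eq:Q} and Fatou's lemma then complete the proof.

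Let $\gamma=(\gamma_0,\dots,\gamma_n)$ be one of the $n!$ shortest paths from $0$ to
$y$, and let $\Omega=\Lambda\setminus\gamma$. The Schur complement of $H_\Lambda-E$
on $\gamma$ is
\[
K=N+\operatorname{diag}(\omega(\gamma_k)),\qquad
N_{kl}=b\,1_{|k-l|=1}-E\delta_{kl}-\Sigma_{kl},\qquad
\Sigma_{kl}=b^2\sum_{\xi\sim\gamma_k,\ \zeta\sim\gamma_l}G_\Omega(\xi,\zeta).
\]
The matrix $N$ is independent of the variables on $\gamma$.

\emph{The self-energy matrix is small.} With probability $1-O(db^2)$, every
$\xi\in\Omega$ adjacent to $\gamma$ satisfies $|\omega(\xi)-S_\Omega(\xi)|>b^2$.
Call this event $\mathcal A$. Use \eqref{eq:schur}, then \eqref{eq:far} with $b^2$
in place of $b$, and then Proposition \ref{prop:fixed} with target $\zeta$ and some
$r<\kappa/4$. This gives
\[
\E\bigl[1_{\mathcal A}|G_\Omega(\xi,\zeta)|\bigr]\le C\ln\lambda\;Z_\Omega(\xi,\zeta),
\]
where the weight $\Gamma=\Gamma(b)$ per step satisfies $2d\Gamma\le q<1$.

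Extend each walk in $Z_\Omega(\xi,\zeta)$ to a walk of $s\ge2$ steps from
$\gamma_k$ to $\gamma_l$. Put $h=0$ if $k=l$, and $h=\max\{2,|k-l|\}$ otherwise.
There are at most $s^h(2d)^{s-h}$ such walks. Indeed, $|k-l|$ prescribed unit steps
must occur among the $s$ steps. When $|k-l|=1$, the first step is not the prescribed
one, so its reverse must occur as a further step. It follows that
\[
\E\bigl[1_{\mathcal A}|\Sigma_{kl}|\bigr]\le
Cb^2\ln\lambda\sum_{s\ge2}s^h(2d)^{s-h}\Gamma^{s-2}=o(d^{-h}),
\]
because $(2db)^2\ln\lambda\to0$. Write $\mathcal P$ for a power of $\ln\lambda$
whose exponent depends only on $n$ and may change from line to line. By Markov's
inequality and $1/d=2\kappa b\ln d$, with probability $1-o(1)$,
\begin{equation}\label{eq:good}
N_{kk}=-E+o(1),\qquad N_{k,k-1}=b(1+o(1)),\qquad
|N_{kl}|\le\mathcal P\,b^{|k-l|}\quad(k\ne l).
\end{equation}

\emph{The change of variables.} Fix the variables outside $\gamma$ so that
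\eqref{eq:good} holds, and fix $\varepsilon\in(0,1)$. Let $\mathcal R$ be the set of
real vectors $\psi=(\psi_0,\dots,\psi_n)$ with
\[
\psi_0=1,\qquad b^{1-\varepsilon}<|\psi_k/\psi_{k-1}|<b^{\varepsilon-1}
\quad(1\le k\le n).
\]
For $\psi\in\mathcal R$, give $\omega(\gamma_k)$ the value
$v_k=-(N\psi)_k/\psi_k$, so that $K\psi=0$. Then
\[
|K_{kk}|\le\sum_{l\ne k}|N_{kl}|\,|\psi_l/\psi_k|\le\mathcal P\,b^{\varepsilon},
\qquad v_k=K_{kk}-N_{kk}=E+o(1).
\]

Let $K'$ be the submatrix of $K$ with rows and columns $1,\dots,n$. Let $K''$ be the
one with rows $1,\dots,n$ and columns $0,\dots,n-1$. Cramer's rule gives
$|\psi_n\det K'|=|\det K''|$.

The terms of $\det K''$ are indexed by bijections $\pi$ from rows to columns, and
$\sum_k(k-\pi(k))=n$ for each of them. The bijection $\pi(k)=k-1$ contributes
$b^n(1+o(1))$. Any other has $\pi(k)\ge k$ for some $k$. It then either uses a
diagonal entry of $K$ or has $\sum_k|k-\pi(k)|\ge n+2$, and so it contributes at
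most $\mathcal P\,b^{n+\varepsilon}$. Thus, uniformly on $\mathcal R$,
\begin{equation}\label{eq:cof}
|\psi_n\det K'|=b^n(1+o(1)).
\end{equation}

In particular $K'$ is invertible, so $(v_1,\dots,v_n)$ determines $\psi$. Moreover,
$\psi$ is the restriction to $\gamma$ of the solution of $H_\Lambda\psi=E\psi$ with
$\psi(0)=1$. Hence $S_\Lambda(0)=v_0$ and $|\Phi_\Lambda(0)|=|\psi_n|$; see Appendix
\ref{app:av}. Since $\partial v_k/\partial\psi_l=-K_{kl}/\psi_k$, the Jacobian of
$\psi\mapsto(v_1,\dots,v_n)$ is $|\det K'|/\prod_{k\ge1}|\psi_k|$. By \eqref{eq:cof}
and the continuity of $\rho$, the image of $\mathcal R$ contributes to the
conditional mean of $|\Phi_\Lambda(0)|\rho(S_\Lambda(0))$ the amount
\begin{equation}\label{eq:path}
b^n\bigl(\rho(E)^{n+1}+o(1)\bigr)\int_{\mathcal R}\prod_{k=1}^n\frac{d\psi_k}{|\psi_k|}
=\bigl(4(1-\varepsilon)b\ln\lambda\bigr)^n\bigl(\rho(E)^{n+1}+o(1)\bigr).
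\end{equation}

\emph{Adding the paths.} All $n!$ paths lie in a cube $\mathcal C$ with $2^n$
vertices. For $\delta>0$, let $\mathcal D_\gamma$ be the event that
$|\omega-E|\le\delta$ on $\gamma\setminus\{0\}$ and $|\omega-E|>\delta$ on
$\mathcal C\setminus\gamma$. These events are disjoint. For large $d$, the first
condition holds on the image of $\mathcal R$. The second concerns only variables
outside $\gamma$, and it holds together with \eqref{eq:good} with probability at
least $1-2^{n+1}M\delta-o(1)$. Summing \eqref{eq:path} over $\gamma$, and letting
$\varepsilon,\delta\to0$ after $d\to\infty$, proves \eqref{eq:lower}.
\end{proof}

\appendix
\section{Appendix}

The two facts below are standard \cite{AW}. We include their proofs for
completeness.

\subsection{Spectral averaging}\label{app:av}

Fix all variables except $\omega(x)$. For $E\notin\sigma(H_{\Lambda_x})$, put
$\psi^E=\delta_x-G_{\Lambda_x}t(\cdot,x)$. Then
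\[
(H_\Lambda-E)\psi^E=\bigl(\omega(x)-S_\Lambda(x)\bigr)\delta_x,\qquad
\partial_ES_\Lambda(x)=\|\psi^E\|^2,\qquad|\psi^E(y)|=|\Phi_\Lambda(x)| .
\]
Such an $E$ is an eigenvalue of $H_\Lambda$ exactly when $S_\Lambda(x)=\omega(x)$,
and it is then simple. Any given number, in particular any point of
$\sigma(H_{\Lambda_x})$, has an eigenvector that is nonzero at $x$ for at most one
value of $\omega(x)$. So for all but finitely many values of $\omega(x)$,
\[
Q_\Lambda(x,y;I)=\sum_{E\in I:\ S_\Lambda(x)=\omega(x)}
\frac{|\Phi_\Lambda(x)|}{\partial_ES_\Lambda(x)} .
\]
Integrate against the conditional density of $\omega(x)$, and substitute
$\omega(x)=S_\Lambda(x)$ on each interval of monotonicity. This gives \eqref{eq:Q}.

\subsection{Passing to infinite volume}\label{app:inf}

As $\Lambda\uparrow\mathbb G$, we have $H_\Lambda\to H$ in the strong resolvent
sense, because $T$ is bounded and finitely supported vectors form a core. The total
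variation of a spectral measure on an open interval $I$ is lower semicontinuous
under this limit. By Fatou's lemma, the correlator $Q$ of $H$ satisfies
\[
\E\,Q(x,y;I)\le\liminf_\Lambda\E\,Q_\Lambda(x,y;I).
\]
Thus our upper bounds hold for $H$ on open intervals. If
$\sum_y\E\,Q(x,y;I)<\infty$, the orbit $\{\e^{-isH}1_I(H)\delta_x:s\in\R\}$ is
almost surely precompact. By the RAGE theorem, $1_I(H)\delta_x$ then lies in the
pure point subspace of $H$.

\begin{thebibliography}{99}
\bibitem{ACAT} R.~Abou-Chacra, P.~W.~Anderson and D.~J.~Thouless, A selfconsistent
theory of localization, \emph{J. Phys. C} 6 (1973), 1734--1752.
\bibitem{AL} A.~Aggarwal and P.~Lopatto, Mobility edge for the Anderson model on the
Bethe lattice, arXiv:2503.08949.
\bibitem{A94} M.~Aizenman, Localization at weak disorder: some elementary bounds,
\emph{Rev. Math. Phys.} 6 (1994), 1163--1182.
\bibitem{AM} M.~Aizenman and S.~Molchanov, Localization at large disorder and at
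extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993),
245--278.
\bibitem{ASFH} M.~Aizenman, J.~Schenker, R.~Friedrich and D.~Hundertmark,
Finite-volume fractional-moment criteria for Anderson localization,
\emph{Comm. Math. Phys.} 224 (2001), 219--253.
\bibitem{AW13} M.~Aizenman and S.~Warzel, Resonant delocalization for random
Schr\"odinger operators on tree graphs, \emph{J. Eur. Math. Soc.} 15 (2013),
1167--1222.
\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Random Operators}, American
Mathematical Society, 2015.
\bibitem{And} P.~W.~Anderson, Absence of diffusion in certain random lattices,
\emph{Phys. Rev.} 109 (1958), 1492--1505.
\bibitem{Bapst} V.~Bapst, The large connectivity limit of the Anderson model on tree
graphs, \emph{J. Math. Phys.} 55 (2014), 092101.
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer, Absence of diffusion in the Anderson tight
binding model for large disorder or low energy, \emph{Comm. Math. Phys.} 88 (1983),
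151--184.
\bibitem{JS} H.~Jiang and Y.~Shi, Localization for Anderson models with power-law
hopping at non-subcritical decay exponents, arXiv:2612.05335.
\bibitem{KS} H.~Kunz and B.~Souillard, Sur le spectre des op\'erateurs aux
diff\'erences finies al\'eatoires, \emph{Comm. Math. Phys.} 78 (1980), 201--246.
\bibitem{Matos} R.~Matos, On the localization regime of certain random operators
within Hartree--Fock theory, arXiv preprint, May 2023.
\bibitem{MS} R.~Matos and J.~Schenker, Localization and IDS regularity in the
disordered Hubbard model within Hartree--Fock theory, \emph{Comm. Math. Phys.} 382
(2021), 1725--1768.
\bibitem{OA1} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson
models in dimensions at least three, preprint, github.com/openai/math, 2026.
\bibitem{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at
every positive disorder, preprint, github.com/openai/math, 2026.
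\bibitem{PT} A.~P\"onitz and P.~Tittmann, Improved upper bounds for self-avoiding
walks in $\Z^d$, \emph{Electron. J. Combin.} 7 (2000), R21.
\bibitem{Sch} J.~Schenker, How large is large? Estimating the critical disorder for
the Anderson model, \emph{Lett. Math. Phys.} 105 (2015), 1--9.
\bibitem{TBT} E.~Tarquini, G.~Biroli and M.~Tarzia, Critical properties of the
Anderson localization transition and the high-dimensional limit,
\emph{Phys. Rev. B} 95 (2017), 094204.
\bibitem{Weg} F.~Wegner, Bounds on the density of states in disordered systems,
\emph{Z. Phys. B} 44 (1981), 9--15.
\end{thebibliography}

\end{document}
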